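\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\card{\operatorname{card}}
\def\capacity{\operatorname{cap}}
\def\diam{\operatorname{diam}}
\def\supp{\operatorname{supp}}
\def\vol{\operatorname{vol}}
\def\Mod{\operatorname{Mod}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\begin{document}

\title[Periodic points and entropy of quasiregular maps]{Periodic points and entropy of quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 30C65, 37B40, 37C25}

\begin{abstract}
We prove that the periodic points of an entire quasiregular map of transcendental type accumulate at every point of its Julia set. This holds in all dimensions and requires no bound on the dilatation of the iterates. On the other hand, there need not be any repelling periodic point, and the Julia set itself may contain no periodic point. The first result is derived from a substitute for the Pesin--Katok theory which applies to all quasiregular maps: if the entropy of an ergodic measure exceeds the logarithm of the inner dilatation, then preimages of small balls shrink exponentially along typical backward orbits, and the measure is a limit of periodic orbits. The threshold and the rate are sharp. We also show that the entropy of a quasiregular self-map of degree $d$ and inner dilatation $K$ of a closed manifold lies between $\log(d/K)$ and $\log\max\{d,K\}$.
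\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

A central theorem of Fatou~\cite{Fatou19} and Julia~\cite{Julia18} identifies the Julia set of a rational function with the closure of its repelling periodic points. For transcendental entire functions this was established in two stages. In 1926, Fatou~\cite{Fatou26} proved that every point of the Julia set is a limit of periodic points, and in 1968 Baker~\cite{Baker68} showed that these points may be taken to be repelling. We shall determine what becomes of these two theorems for quasiregular maps of $\R^n$, where $n\ge2$. (Quasiregularity, the dilatations $K(f)$ and $K_I(f)$, and capacity are reviewed in section~\ref{prelim}.)

A quasiregular map $f\colon\R^n\to\R^n$ is of \emph{transcendental type} if it has an essential singularity at $\infty$. An iteration theory for these maps was founded by Bergweiler and Nicks~\cite{BN}, following work of Sun and Yang~\cite{SunYang} on $S^2$ and of Bergweiler~\cite{FJ} on $S^n$. Since the dilatation of the iterates $f^k$ may grow exponentially, normal families are of little use, and the \emph{Julia set} $J(f)$ is defined to consist of the points $x$ such that the complement of
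\[
O^+_f(W)=\bigcup_{k=1}^\infty f^k(W)
\]
has capacity zero for each neighbourhood $W$ of $x$. It is closed and completely invariant. It is non-empty if $f$ is of transcendental type~\cite{BN}, and also if $f$ is a self-map of $S^n$ with $\deg f>K_I(f)$; see~\cite{FJ}.

The relation between $J(f)$ and the periodic points is missing from this theory. Siebert~\cite{Siebert06} proved that a map of transcendental type has infinitely many periodic points of each period $p\ge 2$, but this does not locate them near a given point. Accumulation of periodic points on the Julia set is known when the dilatation of the iterates is bounded~\cite{Siebert04,OP}, where a rescaling argument is available. It is also known for some explicit analogues of the sine and exponential functions~\cite{FletcherSine,Tsantaris}. We shall obtain it for all maps of transcendental type, in a quantitative form for which we need the following notation.

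\begin{definition}\label{D1}
Let $W$ be an open set and $B$ a domain. An \emph{island of $f^k$ over $B$ in $W$} is a component of $f^{-k}(B)$ whose closure is a compact subset of $W$. The number of these islands is denoted by $N_k(W,B)$.
\end{definition}

If $B$ is a ball, then every island of $f^k$ over $B$ in $B$ contains a fixed point of $f^k$; see Lemma~\ref{islands}.

\begin{theorem}\label{Tdense}
Let $f\colon\R^n\to\R^n$ be a quasiregular map of transcendental type. Then the periodic points of $f$ accumulate at every point of $J(f)$.

More precisely, let $W$ be an open set which meets $J(f)$. Then for every $h>0$ there is a ball $B\subset W$ such that
\begin{equation}\label{1a}
N_k(B,B)\ge e^{hk}\quad\text{for all large }k.
\end{equation}
In particular,
\[
\lim_{k\to\infty}\frac1k\log\card\{x\in W: f^k(x)=x\}=\infty .
\]
\end{theorem}

The complement of $J(f)$ may also contain many periodic points. The islands, however, characterize the Julia set, as the repelling periodic points do in the classical case.

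\begin{cor}\label{Cchar}
Let $f$ be as in Theorem~\ref{Tdense}. Then $x\in J(f)$ if and only if every neighbourhood of $x$ contains a ball $B$ such that $N_k(B,B)>K_I(f)^k$ for some $k\in\N$.
\end{cor}

Thus Fatou's theorem extends in full generality. Baker's theorem does not. We call a periodic point $\xi$ of period $p$ \emph{repelling} if some neighbourhood of $\xi$ contains no forward orbit of $f^p$ other than that of $\xi$. This is a weaker requirement than the usual ones.

\begin{theorem}\label{Tbaker}
For every $n\ge2$ there is a quasiregular map $f\colon\R^n\to\R^n$ of transcendental type without repelling periodic points. If $n$ is even, then $f$ can be chosen so that, in addition, $J(f)$ contains no periodic point. If $n=2$, this is possible with $K(f)$ arbitrarily close to~$1$.
\end{theorem}

Theorem~\ref{Tdense} will be deduced from two general results on the ergodic theory of quasiregular maps. From now on $M$ stands for $\R^n$ or for a \emph{closed manifold}, by which we mean a compact, connected, oriented Riemannian $n$-manifold without boundary. Invariant measures are always Borel probability measures with compact support. For such a measure $\nu$ we denote the entropy by $h_\nu(f)$ and the natural extension by $\hat\nu$. So $\hat\nu$ is the shift-invariant measure on the space of orbits $\hat x=(x_j)_{j\in\Z}$ in $\supp\nu$, with $f(x_j)=x_{j+1}$, for which $x_0$ has distribution~$\nu$.

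\begin{theorem}\label{Tshrink}
Let $f\colon M\to M$ be quasiregular and let $\nu$ be an ergodic invariant measure with
\begin{equation}\label{1b}
h_\nu(f)>\log K_I(f).
\end{equation}
Let $0<\lambda<(h_\nu(f)-\log K_I(f))/n$. Then for $\hat\nu$-almost every $\hat x$ there exists $r>0$ such that, for all $k\ge0$, the component of $f^{-k}(B(x_0,r))$ which contains $x_{-k}$ has diameter at most $e^{-\lambda k}$.
\end{theorem}

\begin{theorem}\label{Tclose}
Let $f$ and $\nu$ be as in Theorem~\ref{Tshrink}. Then $\nu$ is a weak limit of invariant measures carried by periodic orbits. Moreover, if $h<h_\nu(f)$, then every open set which meets $\supp\nu$ contains a ball $B$ such that $N_k(B,B)\ge e^{hk}$ for infinitely many~$k$.
\end{theorem}

Both theorems fail if equality is allowed in~\eqref{1b}, and the bound for $\lambda$ cannot be increased; see Example~\ref{Ex1}. Theorem~\ref{Tclose} is an analogue of Katok's theorem~\cite{Katok} on hyperbolic measures of $C^{1+\alpha}$-diffeomorphisms. Theorem~\ref{Tshrink} corresponds to the lower bounds for Lyapunov exponents of holomorphic endomorphisms due to Briend and Duval~\cite{BD} and de Th\'elin~\cite{deThelin}. These results rely on the derivative along typical orbits. In our situation $f$ need not be differentiable at any point of $\supp\nu$. Moreover, $\nu$ may be carried by the branch set, so that no inverse branches are available.

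In order to apply these theorems we need measures of large entropy. Let $h(f)$ be the supremum of the topological entropy of $f|_X$ over all compact sets $X$ with $f(X)\subset X$. By the variational principle, $h(f)$ is also the supremum of $h_\nu(f)$ over all ergodic invariant measures~$\nu$.

\begin{theorem}\label{Tent}
Let $f\colon M\to M$ be a non-constant quasiregular map.
\begin{itemize}
\item[(i)] If $M=\R^n$ and $f$ is of transcendental type, then $h(f)=\infty$.
\item[(ii)] If $M$ is closed, then
\[
\log\frac{\deg f}{K_I(f)}\le h(f)\le\log\max\{\deg f,K_I(f)\}.
\]
\item[(iii)] If $M$ is closed, $n=2$ and $\deg f>K(f)$, then $h(f)=\log\deg f$.
\end{itemize}
\end{theorem}

For entire functions, (i) is due to Wendt~\cite{Wendt} and to Benini, Forn{\ae}ss and Peters~\cite{BFP}. The upper bound in (ii) sharpens Gromov's inequality $h(f)\le\log\deg f+n\log K_O(f)$; see~\cite{Gromov,KOPS}. In particular, the term involving the dilatation can be dropped as soon as $\deg f\ge K_I(f)$. The lower bound takes the place of the Misiurewicz--Przytycki inequality~\cite{MP} for $C^1$-maps, which is false for quasiregular maps. Both bounds are attained. Applied to the iterates of a uniformly quasiregular map they give the formula $h(f)=\log\deg f$, which Kangasniemi, Okuyama, Pankka and Sahlsten~\cite{KOPS} proved when $M$ is not a rational homology sphere.

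For the quasiregular analogues of rational functions we obtain the following result. Here $i(x,f)$ is the local index.

\begin{theorem}\label{Tsphere}
Let $f\colon S^n\to S^n$ be quasiregular with $\deg f>K_I(f)$. Suppose that one of the following conditions holds:
\begin{itemize}
\item[(a)] $\deg f>K_I(f)^2$,
\item[(b)] $n=2$,
\item[(c)] $\deg f>K_I(f)\,i(x,f)$ for all $x\in J(f)$.
\end{itemize}
Then $h(f)>\log K_I(f)$, and for each $h<h(f)$ every open set which meets $J(f)$ contains a ball $B$ satisfying~\eqref{1a}. In particular, the periodic points accumulate at every point of $J(f)$.
\end{theorem}

We do not know whether the last conclusion follows from $\deg f>K_I(f)$ alone when $n\ge3$.

Our starting point for Theorem~\ref{Tshrink} is the area argument of Lyubich~\cite{Lyubich} and of Freire, Lopes and Ma\~n\'e~\cite{FLM}: a typical component of $f^{-k}(B(x_0,r))$ has volume at most about $e^{-kh_\nu(f)}$. The difficulty is to pass from volume to diameter, since both the dilatation and the degree of $f^k$ on this component may grow exponentially. Poletsky's inequality shows that, for most paths in the ball, all lifts are short. Using~\eqref{1b} a second time, now for the forward orbit, we find such a path issuing from $x_0$ itself. Finally, a topological argument shows that subexponentially many short lifts suffice to reach any boundary point of the component from $x_{-k}$, however large the degree is.

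Section~\ref{prelim} contains the results that we quote. In section~\ref{balls} we study preimages of small balls and give the topological argument just mentioned. Theorems~\ref{Tshrink} and~\ref{Tclose} are proved in section~\ref{large} and Theorem~\ref{Tent} in section~\ref{bounds}. In section~\ref{main} we combine them to obtain Theorems~\ref{Tdense} and~\ref{Tsphere}. The examples, including those of Theorem~\ref{Tbaker}, are in section~\ref{examples}.

\section{Quasiregular maps, modulus and capacity}\label{prelim}

Our references are~\cite{Rickman93} for quasiregular maps, \cite{MR} for their extension to Riemannian manifolds, and~\cite{PU,Walters} for ergodic theory. We write $|x-y|$ for the distance in $M$, and $B(x,r)$, $\overline B(x,r)$ and $S(x,r)$ for open balls, closed balls and spheres. When we speak of a ball $B$ in a closed manifold, its radius is understood to be less than the injectivity radius.

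A continuous map $f$ of class $W^{1,n}_{\rm loc}$ is \emph{quasiregular} if there are constants $K_O,K_I\ge1$ with
\[
|Df|^n\le K_OJ_f\quad\text{and}\quad J_f\le K_I\min_{|v|=1}|Df\,v|^n
\]
almost everywhere, where $J_f$ is the Jacobian. The least such constants are $K_O(f)$ and $K_I(f)$, and $K(f)$ is their maximum. We have $K_O(f)\le K_I(f)^{n-1}$ and $K_I(f^k)\le K_I(f)^k$. In the rest of this section $f$ is a non-constant quasiregular map.

Such a map is open, discrete and sense-preserving. When preimages are counted \emph{with multiplicity}, the point $x$ has weight $i(x,f)$. If $V$ is a relatively compact component of the preimage of a domain $V'$, then $f\colon V\to V'$ is proper and $f(\partial V)=\partial V'$. All points of $V'$ have the same number of preimages in $V$, counted with multiplicity, and this number is the degree of $f|_V$. Every path in $V'$ has a lift in $V$ starting at any prescribed preimage of its initial point. We denote by $U(x,f,r)$ the component of $f^{-1}(B(f(x),r))$ containing $x$. It shrinks to $x$ as $r\to0$, and for small $r$ it contains no preimage of $f(x)$ other than $x$. For all this see~\cite[Sections I.4 and II.3]{Rickman93}.

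A Borel function $\rho\colon M\to[0,\infty]$ is \emph{admissible} for a path family $\Gamma$ if $\int_\gamma\rho\,ds\ge1$ for all locally rectifiable $\gamma\in\Gamma$. The \emph{modulus} $\Mod\Gamma$ is the infimum of $\int_M\rho^n$ over all admissible $\rho$. The first lemma is Poletsky's inequality~\cite[Theorem II.8.1]{Rickman93}.

\begin{lemma}\label{poletsky}
For every path family $\Gamma$ in the domain of $f$ we have $\Mod f(\Gamma)\le K_I(f)\Mod\Gamma$.
\end{lemma}

The next one restates the lower bound for the modulus of paths in a spherical cap~\cite[Theorem 10.2]{Vaisala}. The whole sphere counts as a cap.

\begin{lemma}\label{caps}
There is a constant $b=b(n)>0$ with the following property. If $S\subset\R^n$ is a sphere of radius $t$ and $\rho\ge0$ is a Borel function with $t\int_S\rho^n<b$, then any two points of an open cap of $S$ can be joined in this cap by a rectifiable path $\gamma$ with $\int_\gamma\rho\,ds<1$.
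\end{lemma}

For an open set $A\subset\R^n$ and a compact set $C\subset A$, the \emph{capacity} $\capacity(A,C)$ is the infimum of $\int|\nabla u|^n$ over all $u\in C_0^\infty(A)$ with $u\ge1$ on $C$. For $s<r$ we have
\begin{equation}\label{ring}
\capacity(B(x,r),\overline B(x,s))=\omega_{n-1}(\log(r/s))^{1-n},
\end{equation}
where $\omega_{n-1}$ is the area of the unit sphere. A compact set $C$ has \emph{capacity zero} if $\capacity(A,C)=0$ for some bounded $A$, and a closed set has capacity zero if all its compact subsets do. This notion is carried over to $S^n=\R^n\cup\{\infty\}$ by M\"obius maps. The following estimates can be found in~\cite[Theorems II.10.11 and II.10.9]{Rickman93} and~\cite[Theorem 10.12]{Vaisala}.

\begin{lemma}\label{capacities}
Let $A\subset\R^n$ be a bounded domain, let $C\subset A$ be compact, and let $f$ be defined near $\overline A$, with values in $\R^n$.
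\begin{itemize}
\item[(i)] If each point of $f(C)$ has at least $m$ preimages in $C$, counted with multiplicity, then $m\capacity(f(A),f(C))\le K_I(f)\capacity(A,C)$.
\item[(ii)] If $f\colon A\to f(A)$ is proper and of degree at most $m$, then $\capacity(A,C)\le mK_O(f)\capacity(f(A),f(C))$.
\item[(iii)] If $S(x,t)$ meets both $C$ and $\R^n\setminus A$ for $t_1<t<t_2$, then $\capacity(A,C)\ge c_n\log(t_2/t_1)$, where $c_n>0$ depends only on $n$.
\end{itemize}
\end{lemma}

By (i), compact sets of capacity zero have images of capacity zero. We also use the following two results, of Wallin~\cite{Wallin} and of Bergweiler~\cite[Theorem 3.2]{FJ}, respectively.

\begin{lemma}\label{wallin}
Let $\beta>n-1$. A compact set of capacity zero has Hausdorff measure zero with respect to the gauge function $(\log(1/t))^{-\beta}$.
\end{lemma}

\begin{lemma}\label{average}
Let $F\subset S^n$ be a closed set of positive capacity and let $\theta>1$. There is a constant $C$ such that, for every quasiregular map $g\colon B(a,\theta r)\to S^n\setminus F$, the spherical average over $y\in S^n$ of the number of $y$-points of $g$ in $\overline B(a,r)$ is at most $CK_I(g)$.
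\end{lemma}

The next lemma collects theorems of Rickman~\cite{Rickman80} and Miniowitz~\cite[Theorem 5]{Miniowitz}, and a growth estimate~\cite[Lemma 3.4]{Bergweiler06}.

\begin{lemma}\label{picard}
If $f\colon\R^n\to\R^n$ is of transcendental type, then some point has infinitely many preimages, and $\max_{|x|=r}|f(x)|/r\to\infty$ as $r\to\infty$.

There is an integer $q=q(n,K)$ such that a family of quasiregular maps of a domain into $\R^n$, with dilatation at most $K$, is normal if there exists $\delta>0$ such that each member omits $q$ points whose chordal distances from each other and from $\infty$ are at least~$\delta$.
\end{lemma}

We end this section with three properties of islands.

\begin{lemma}\label{islands}
Let $f\colon M\to M$ be a non-constant quasiregular map.
\begin{itemize}
\item[(i)] If $W$ is open and $B,B'$ are domains, then
\[
N_{k+l}(W,B')\ge N_k(W,B)\,N_l(B,B').
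\]
\item[(ii)] If $B$ is a ball, then each island of $f^k$ over $B$ in $B$ contains a fixed point of $f^k$.
\item[(iii)] Let $M=\R^n$ or $M=S^n$, and let $B$ be a ball with $N_p(B,B)>K_I(f)^p$ for some $p\in\N$. Then there is a closed set $F$ of capacity zero such that each point of $M\setminus F$ lies in $f^s(B)$ for all large~$s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $V$ be an island of $f^k$ over $B$ in $W$ and $V'$ an island of $f^l$ over $B'$ in $B$. Then $V\cap f^{-k}(V')$ is a non-empty union of components of $f^{-k-l}(B')$. Different pairs $(V,V')$ give disjoint sets.

(ii) Use normal coordinates in which $B=B(0,r)$. On the boundary of an island $V$ we have $|f^k(x)|=r>|x|$. Hence $f^k(x)-x$ and $f^k(x)$ have the same Brouwer degree on $V$ with respect to $0$, and this degree is positive.

(iii) Choose $N>K_I(f)^p$ of the islands, with $N$ finite. They lie in a smaller concentric ball $B'$. For $j\ge1$ and $0\le m<p$, each point of the open set $f^m(B)$ has at least $N^j$ preimages under $f^{pj+m}$ in $B'$. Since $N^j/K_I(f^{pj+m})\to\infty$, Lemma~\ref{average} shows that
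\[
F_m=M\setminus\bigcup_{j=1}^\infty f^{pj+m}(B)
\]
has capacity zero. As $f^p(B)\supset B$, this union is increasing. Thus we may take $F=F_0\cup\dots\cup F_{p-1}$.
\end{proof}

\section{Preimages of small balls}\label{balls}

In this section $f\colon M\to M$ is a non-constant quasiregular map, $X$ is a compact set with $f(X)\subset X$, and $K>K_I(f)$. Let $X'$ be the set of points at distance at most $1$ from $X$. We fix $m_0\in\N$ such that no point has more than $m_0$ preimages in $X'$, counted with multiplicity.

We choose $0<\eps_1<\eps_0<1$ such that the following holds for all $x\in X$. Normal coordinates centred at $x$ are defined and $2$-bi-Lipschitz on $B(x,2\eps_0)$, we have $f(B(x,\eps_1))\subset B(f(x),\eps_0)$, and in the coordinates centred at $x$ and $f(x)$ the map $f|_{B(x,\eps_1)}$ has inner dilatation at most $K$. In these coordinates, balls and spheres centred at $x$ are Euclidean ones. After decreasing $b$ we may therefore apply Lemma~\ref{caps} to the spheres $S(x,t)$ with $t\le\eps_0$. We shall repeatedly use that a bounded open subset of $\R^n$ whose boundary lies in a closed ball is contained in the interior of that ball.

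\begin{lemma}\label{light}
For $0<\eps\le\eps_1$ there exists $\eps'\in(0,\eps)$ such that $\overline{U(x,f,\eps')}\subset B(x,\eps)$ for all $x\in X$.
\end{lemma}

\begin{proof}
Otherwise there are points $x_m\to x\in X$ and paths from $x_m$ to $S(x_m,\eps/2)$ whose images tend to $f(x)$. Then each sphere $S(x,t)$ with $t<\eps/2$ contains a preimage of $f(x)$. This is impossible since $f$ is discrete.
\end{proof}

\begin{lemma}\label{holes}
Let $x\in X$, $0<r<\eps_1$ and $V=U(x,f^k,r)$. Suppose that $f^j(\overline V)\subset B(f^j(x),\eps_1)$ for $0\le j\le k$. Then, in the coordinates centred at $x$, both $\R^n\setminus V$ and $\partial V$ are connected.
\end{lemma}

\begin{proof}
Let $V^*$ be the union of $V$ and the bounded components of its complement. This is a domain in $B(x,\eps_1)$ with $\partial V^*\subset\partial V$. Since $f^j$ is open, $\partial f^j(V^*)\subset f^j(\partial V)$. If $j<k$ and $f^j(V^*)\subset B(f^j(x),\eps_1)$, then $f^{j+1}(V^*)$ is an open subset of $B(f^{j+1}(x),\eps_0)$ with boundary in $B(f^{j+1}(x),\eps_1)$, and so it is contained in the latter ball. By induction, $f^k(V^*)\subset B(f^k(x),\eps_1)$. As the boundary of this set lies in $S(f^k(x),r)$, we even have $f^k(V^*)\subset B(f^k(x),r)$. Hence $V^*=V$. Finally, a domain in $\R^n$ with connected complement has connected boundary, because $\R^n$ is unicoherent.
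\end{proof}

We need Martio's local distortion estimate~\cite[Theorem III.4.7]{Rickman93} with a constant that does not depend on the point. Uniform versions of this estimate appear in~\cite{FJ}. We include a proof of the one required here.

\begin{lemma}\label{holder}
Put $\alpha(x)=(i(x,f)/K)^{1/(n-1)}$. There exists $A\ge1$ such that
\[
|f(x)-f(y)|\le A|x-y|^{\alpha(x)}\quad\text{for }x\in X\text{ and }|x-y|\le1.
\]
\end{lemma}

\begin{proof}
Write $U(s)=U(x,f,s)$. By Lemma~\ref{light} and uniform continuity there are $r_0,r_1\in(0,\eps_1)$, independent of $x$, with $B(x,r_1)\subset U(r_0)$ and $\overline{U(r_0)}\subset B(x,\eps_1)$. For $0<s<r_0/2$ let $L$ be the largest distance from $x$ to a point of $\overline{U(s)}$, and let $\ell$ be the distance from $x$ to $\partial U(2s)$.

Each point of $\overline B(f(x),s)$ has at least $i(x,f)$ preimages in $\overline{U(s)}$, counted with multiplicity. If $L<r_1$, then Lemma~\ref{capacities}(i) and~\eqref{ring} give
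\[
i(x,f)\Big(\log\frac{r_0}{s}\Big)^{1-n}\le \frac{K}{\omega_{n-1}}\capacity\big(U(r_0),\overline{U(s)}\big)\le K\Big(\log\frac{r_1}{L}\Big)^{1-n}.
\]
Thus $s\le r_0(L/r_1)^{\alpha(x)}$, and this is trivially true if $L\ge r_1$.

By Lemma~\ref{holes}, every sphere $S(x,t)$ with $\ell<t<L$ meets both $\overline{U(s)}$ and the complement of $U(2s)$. Parts (ii) and (iii) of Lemma~\ref{capacities} now show that $L\le C\ell$, with $C$ independent of $x$ and $s$. If $|f(x)-f(y)|=2s$, then $y\notin U(2s)$ and hence $|x-y|\ge\ell\ge L/C$. Since $\alpha$ is bounded on $X$, the conclusion follows when $|f(x)-f(y)|<r_0$. In the remaining case $|x-y|\ge r_1$, and it suffices to increase~$A$.
\end{proof}

The following lemma allows us to do without inverse branches. The point is that its bound does not involve the degree of $f^k$. Branching at the points of the orbit itself costs nothing.

\begin{lemma}\label{chains}
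Let $0<t<r<\eps\le\eps_1$ and let $x_{-k},\dots,x_0\in X$ with $f(x_{-j})=x_{-j+1}$. Put $V_j(s)=U(x_{-j},f^j,s)$ and suppose that
\[
\overline{V_j(r)}\subset B(x_{-j},\eps)\quad\text{for }0\le j\le k.
\]
Let $q$ be the number of $j\in\{1,\dots,k\}$ for which $B(x_{-j},\eps)$ contains a preimage of $x_{-j+1}$ different from $x_{-j}$.

Let $\rho\ge0$ be a Borel function and call a rectifiable path $\gamma$ \emph{short} if $\int_\gamma\rho\,ds<1$. Suppose that some radius of $B(x_0,t)$ is short and that $t\int_{S(x_0,t)}\rho^n<b$. Then every point of $\partial V_k(t)$ can be joined to $x_{-k}$ by a concatenation of at most $2(4m_0)^q$ paths in $V_k(r)$ whose images under $f^k$ are short.
\end{lemma}

\begin{proof}
By a \emph{$j$-link} we mean a path in $V_j(r)$ whose image under $f^j$ is short. By Lemma~\ref{caps}, every point of $\partial V_0(t)$ is joined to $x_0$ by at most two $0$-links. Suppose that every point of $\partial V_{j-1}(t)$ is joined to $x_{-j+1}$ by at most $R$ links of level $j-1$, where $R\ge1$.

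Let $y_1=x_{-j},y_2,\dots,y_m$ be the distinct preimages of $x_{-j+1}$ in $V_j(r)$, so that $m\le m_0$. Let $A_i$ be the set of points of $\partial V_j(t)$ which are joined to $y_i$ by at most $R$ links of level $j$. If $z\in\partial V_j(t)$, then $f(z)\in\partial V_{j-1}(t)$, and a chain of links from $f(z)$ to $x_{-j+1}$ has a lift in $V_j(r)$ starting at $z$. Therefore
\[
\partial V_j(t)=A_1\cup\dots\cup A_m.
\]
If $m=1$, the bound $R$ thus remains valid at level $j$. It suffices to show that the bound $4m_0R$ is valid in any case.

Lifting the short radius by $f^j$, starting at $x_{-j}$, we see that $A_1\ne\emptyset$. Next we claim that each $z\in\overline{A_i}$ is joined to $y_i$ by at most $R+1$ links. Choose $s$ so small that $U=U(z,f^j,s)$ lies in $V_j(r)$ and contains no other preimage of $f^j(z)$ under $f^j$. Take $z'\in A_i\cap U$. By Lemma~\ref{caps} there is a short path from $f^j(z')$ to $f^j(z)$ in $f^j(U)$, provided $z'$ is close enough to $z$. Its lift in $U$ starting at $z'$ has to end at $z$. This proves the claim.

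By Lemma~\ref{holes}, the set $\partial V_j(t)$ is connected. Hence each non-empty $\overline{A_i}$ can be reached from $\overline{A_1}$ in at most $m-1$ steps, each leading from one of the sets $\overline{A_1},\dots,\overline{A_m}$ to another one which meets it. So every point of $\partial V_j(t)$ is joined to $y_1$ by at most $R+2(m-1)(R+1)\le4m_0R$ links.
\end{proof}

\section{Measures of large entropy}\label{large}

Let $f$ and $\nu$ be as in Theorem~\ref{Tshrink} and put $X=\supp\nu$. Throughout this section we fix $\lambda>0$, $K>K_I(f)$ and $h$ such that
\begin{equation}\label{4a}
\log K+n\lambda<h<h_\nu(f).
\end{equation}
This can be done with any $\lambda$ allowed in Theorem~\ref{Tshrink}, and also with any $h$ between $\log K_I(f)$ and $h_\nu(f)$. We keep the notation of section~\ref{balls}.

Choose a finite Borel partition $\mathcal P$ of $M$ whose elements have boundaries of $\nu$-measure zero and whose entropy $H=h_\nu(f,\mathcal P)$ exceeds $h$. Take $\delta>0$ with
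\begin{equation}\label{4b}
H-h\ge(2n+5)\delta.
\end{equation}
A \emph{word} is a finite sequence of elements of $\mathcal P$. For $z\in M$ let $w_m(z)$ be the word formed by the elements containing $z,f(z),\dots,f^{m-1}(z)$. For a word $w$ of length $m$ put $[w]=\{z:w_m(z)=w\}$. Two words of length $m$ are called \emph{neighbours} if they differ in at most $\eta m$ places. Here $\eta>0$ is chosen so small that $(4m_0)^\eta\le e^\delta$ and that, for every $m$, a word of length $m$ has at most $e^{\delta m}$ neighbours.

For $0<\eps\le\eps_1$ let $E$ be the set of all $x\in X$ such that $B(x,\eps)$ meets two elements of $\mathcal P$ or contains a preimage of $f(x)$ different from $x$. As $\eps\to0$, this Borel set decreases to a set of measure zero. We fix $\eps$ such that $\nu(E)<\eta$, and take $\eps'$ from Lemma~\ref{light}.

For $k_0\in\N$ let $G=G(k_0)$ be the set of orbits $\hat x$ such that
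\begin{gather}
\card\{j:-k\le j<l,\ x_j\in E\}\le\eta(k+l),\label{4c}\\
\nu([w_{k+l}(x_{-k})])\le e^{-(H-\delta)(k+l)}\label{4d}
\end{gather}
whenever $k,l\ge0$ and $k+l\ge k_0$.

\begin{lemma}\label{good}
We have $\hat\nu(G(k_0))\to1$ as $k_0\to\infty$.
\end{lemma}

\begin{proof}
The measure $\hat\nu$ is ergodic. Birkhoff's theorem, applied to the shift and to its inverse, shows that almost every $\hat x$ satisfies~\eqref{4c} when $k+l$ is large. For~\eqref{4d} we follow the proof of the Shannon--McMillan--Breiman theorem. The non-negative functions
\[
I_m(x)=\log\frac{\nu([w_m(f(x))])}{\nu([w_{m+1}(x)])}
\]
converge almost everywhere to a function with integral $H$. By monotone convergence there exists $N$ such that $g=\inf_{m\ge N}I_m$ satisfies $H-\delta<\int g\,d\nu\le H$. Now
\[
-\log\nu([w_{k+l}(x_{-k})])=\sum_{j=-k}^{l-1}I_{l-1-j}(x_j)\ge\sum_{j=-k}^{l-1-N}g(x_j),
\]
and Birkhoff's theorem applies as before.
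\end{proof}

By~\eqref{4d} and the choice of $\eta$, every word $v$ of length $k+l\ge k_0$ satisfies
\begin{equation}\label{4e}
\hat\nu\{\hat x\in G: w_{k+l}(x_{-k})\text{ is a neighbour of }v\}\le e^{-(H-2\delta)(k+l)}.
\end{equation}
We use this to show that $x_0$ is well spread out even if its past is prescribed. Put $\alpha_0=K^{1/(1-n)}<1$ and $A_1=A^{1/(1-\alpha_0)}$, with $A$ as in Lemma~\ref{holder}. That lemma gives $|f(x)-f(y)|/A_1\le(|x-y|/A_1)^{\alpha_0}$ for $x\in X$ and $|x-y|\le1$. Define
\[
s_l=A_1(\eps/A_1)^{\alpha_0^{-l}}\quad\text{for }l\ge0.
\]
These numbers decrease from $s_0=\eps$ to $0$, and there is a constant $C_0$ with
\begin{equation}\label{4f}
\log\frac{s_l}{s_{l+1}}\le\log\frac1{s_{l+1}}\le C_0K^{l/(n-1)}.
\end{equation}
If $|x_0-z|<s_l$, then $|x_j-f^j(z)|<s_{l-j}\le\eps$ for $0\le j\le l$. So $x_j$ and $f^j(z)$ lie in the same element of $\mathcal P$ unless $x_j\in E$. Given a word $w$ of length $k$, we apply~\eqref{4c} and~\eqref{4e}, with $v$ the word $w$ followed by $w_l(z)$. We obtain
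\begin{equation}\label{4g}
\hat\nu\{\hat x\in G: w_k(x_{-k})=w,\ |x_0-z|<s_l\}\le e^{-(H-2\delta)(k+l)}
\end{equation}
for all $z\in M$ and all $k,l\ge 0$ with $k+l\ge k_0$.

\begin{proof}[Proof of Theorem~\ref{Tshrink}]
Put $V_k(r)=U(x_{-k},f^k,r)$. We shall show that for almost every $\hat x\in G$ there exists $r>0$ such that
\begin{equation}\label{4h}
\diam V_k(r)<\min\{\eps',e^{-\lambda k}\}\quad\text{for all }k\ge0.
\end{equation}
By Lemma~\ref{good} this is sufficient.

For a word $w$ of length $k\ge k_0$ let $U_w$ be the set of $z\in X'$ such that $w_k(z)$ is a neighbour of $w$. Then $\sum_w\vol U_w\le e^{\delta k}\vol X'$, the sum being over all words of length $k$. Let $\Gamma_w$ be the family of all paths in $U_w$ of diameter at least $e^{-(\lambda+2\delta)k}$. The characteristic function of $U_w$, multiplied by $e^{(\lambda+2\delta)k}$, is admissible for $\Gamma_w$. By Lemma~\ref{poletsky} there are thus functions $\rho_w$, admissible for $f^k(\Gamma_w)$, such that
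\begin{equation}\label{4i}
\sum_w\int_M\rho_w^n\le C_1K^ke^{(n\lambda+(2n+1)\delta)k},
\end{equation}
where $C_1=2\vol X'$. For $k\ge k_0$ and $l\ge0$ put
\[
Q_{k,l}(\hat x)=\int_{B(x_0,s_l)}\rho_w^n,\quad\text{where }w=w_k(x_{-k}).
\]
Fubini's theorem and~\eqref{4g}, followed by~\eqref{4i}, \eqref{4a} and~\eqref{4b}, yield
\[
K^l\int_GQ_{k,l}\,d\hat\nu\le K^le^{-(H-2\delta)(k+l)}\sum_w\int_M\rho_w^n\le C_1e^{-2\delta(k+l)}.
\]
Hence $\sum_{k,l}e^{\delta(k+l)}K^lQ_{k,l}$ is integrable over $G$. So for almost every $\hat x\in G$ there is a constant $C_2$ such that
\begin{equation}\label{4j}
K^lQ_{k,l}(\hat x)\le C_2e^{-\delta(k+l)}\quad\text{for }k\ge k_0\text{ and }l\ge0.
\end{equation}

We fix such an orbit and write $\rho_k=\rho_{w_k(x_{-k})}$. Applying H\"older's inequality on each of the shells $s_{l+1}\le|z-x_0|<s_l$, and using~\eqref{4f} and~\eqref{4j}, we find that
\[
\int_{B(x_0,\eps)}\frac{\rho_k(z)\,dz}{|z-x_0|^{n-1}}
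\le C_3\sum_{l=0}^\infty Q_{k,l}^{1/n}\Big(\log\frac{s_l}{s_{l+1}}\Big)^{(n-1)/n}\le C_4e^{-\delta k/n},
\]
with $C_3$ and $C_4$ independent of $k$. Up to a bounded factor, the left side is the average of $\int_\gamma\rho_k\,ds$ over the radii $\gamma$ of $B(x_0,\eps)$. We can therefore choose $k_1\ge k_0$ such that for every $k>k_1$ some radius $\gamma$ of $B(x_0,\eps)$ satisfies $\int_\gamma\rho_k\,ds<1$, and such that
\begin{equation}\label{4k}
k^2Q_{k,0}<b\quad\text{and}\quad4e^{-(\lambda+\delta)k}<\min\{\eps',e^{-\lambda k}\}\quad\text{for }k>k_1.
\end{equation}

We finish by an induction in which the radius decreases slightly at each step, as in Przytycki's method of shrinking neighbourhoods~\cite{Przytycki}. Put $r_k=(1+1/k)r$. We claim that if $r$ is small, then
\begin{equation}\label{4l}
\diam V_j(r_k)<\min\{\eps',e^{-\lambda j}\}\quad\text{for }0\le j\le k
\end{equation}
holds for all $k\ge k_1$. This implies~\eqref{4h}. We choose $r$ so that~\eqref{4l} holds for $k=k_1$.

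Let $k>k_1$ and suppose that~\eqref{4l} holds with $k-1$ in place of $k$. Then $\overline{V_j(r_{k-1})}\subset B(x_{-j},\eps)$ for $0\le j\le k$, where the case $j=k$ follows from Lemma~\ref{light}. Together with~\eqref{4c} this shows that
\[
V_k(r_{k-1})\subset U_w,\quad\text{where }w=w_k(x_{-k}).
\]
Since $\log(r_{k-1}/r_k)\ge1/k^2$ and
\[
\int_{r_k}^{r_{k-1}}\Big(t\int_{S(x_0,t)}\rho_k^n\Big)\frac{dt}t\le Q_{k,0},
\]
there is, by~\eqref{4k}, some $t\in(r_k,r_{k-1})$ with $t\int_{S(x_0,t)}\rho_k^n<b$. So Lemma~\ref{chains} applies with $\rho=\rho_k$ and the radii $t$ and $r_{k-1}$, and we have $q\le\eta k$ by~\eqref{4c}. The paths which it provides lie in $U_w$. They do not belong to $\Gamma_w$, because $\rho_k$ is admissible for $f^k(\Gamma_w)$. Hence each of them has diameter less than $e^{-(\lambda+2\delta)k}$. It follows that the distance from $x_{-k}$ to any point of $\partial V_k(t)$, and thus to any point of $V_k(t)$, is at most
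\[
2(4m_0)^{\eta k}e^{-(\lambda+2\delta)k}\le2e^{-(\lambda+\delta)k}.
\]
In view of~\eqref{4k} this proves~\eqref{4l}.
\end{proof}

\begin{lemma}\label{count}
Every open set $W$ which meets $X$ contains a ball $B$, also meeting $X$, with the following property. If $Z$ is any open set which meets $X$, then $N_k(Z,B)\ge e^{hk}$ for infinitely many $k$.
\end{lemma}

\begin{proof}
Since $\nu(W)>0$, we can choose $k_0$ and $r$ such that the set of $\hat x\in G(k_0)$ which satisfy $x_0\in W$ and~\eqref{4h} has positive measure. (This set is measurable since $\diam V_k(r)$ is lower semicontinuous in $\hat x$.) There is then a ball $B\subset W$ of diameter less than $r$ such that the subset $G'$ where $x_0\in B$ still has positive measure.

Let $Z'$ be an open set which meets $X$ and has compact closure in $Z$. By ergodicity there exists $c>0$ such that
\[
G'_k=\{\hat x\in G':x_{-k}\in Z'\}
\]
has measure at least $c$ for infinitely many $k$. Let $k$ be large and $\hat x\in G'_k$. The component $V$ of $f^{-k}(B)$ containing $x_{-k}$ lies in $V_k(r)$. By~\eqref{4h} it is an island in $Z$. Moreover, by~\eqref{4h} and~\eqref{4c}, the word $w_k(z)$ is a neighbour of $w_k(x_{-k})$ for all $z\in V$. Thus~\eqref{4e} shows that the orbits $\hat y\in G$ with $y_{-k}\in V$ form a set of measure at most $e^{-(H-2\delta)k}$. Consequently $N_k(Z,B)\ge\hat\nu(G'_k)e^{(H-2\delta)k}$. Since $H-2\delta>h$, the lemma follows.
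\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tclose}]
The second assertion is the case $Z=B$ of Lemma~\ref{count}. For the first one, note that almost every $\hat x$ has the following three properties: \eqref{4h} holds for some $r$, we have $\liminf_{k\to\infty}|x_{-k}-x_0|=0$, and the equidistributions on $x_{-1},\dots,x_{-k}$ converge weakly to $\nu$. For such an orbit there are infinitely many $k$ for which $V_k(r)$ is an island over $B(x_0,r)$ in $B(x_0,r)$. By Lemma~\ref{islands}(ii) it contains a fixed point $\xi_k$ of $f^k$. Since $|f^{k-j}(\xi_k)-x_{-j}|\le e^{-\lambda j}$ for $0\le j\le k$, the invariant measures on the orbits of the $\xi_k$ converge weakly to~$\nu$.
\end{proof}

We record one more consequence of~\eqref{4g}.

\begin{lemma}\label{thick}
If $M=\R^n$ or $M=S^n$, then $X$ is not covered by countably many compact sets of capacity zero.
\end{lemma}

\begin{proof}
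Choose $k_0$ with $\hat\nu(G)>0$ and let $\sigma$ be the image of $\hat\nu|_G$ under $\hat x\mapsto x_0$. By~\eqref{4g} with $k=0$ we have $\sigma(B(z,s_l))\le e^{-hl}$ for all $z$ and all $l\ge k_0$. Put $\beta=(n-1)h/\log K$, so that $\beta>n-1$. Using~\eqref{4f} we obtain $\sigma(\overline B(z,t))\le C_0^\beta(\log(1/t))^{-\beta}$ for $s_{l+1}\le t<s_l$, and hence for all small $t$. By Lemma~\ref{wallin}, the measure $\sigma$ vanishes on compact sets of capacity zero. But $\sigma(X)>0$.
\end{proof}

\section{Bounds for the entropy}\label{bounds}

In the next two lemmas $f\colon M\to M$ is a non-constant quasiregular map and $X$ is a non-empty compact set with $f(X)\subset X$. As in~\cite{BN}, a periodic point $\xi$ of period $p$ is \emph{attracting} if $f^{pk}\to\xi$ uniformly near~$\xi$.

\begin{lemma}\label{index}
If $X$ contains no attracting periodic point, then every invariant measure $\mu$ on $X$ satisfies
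\[
\int\log i(x,f)\,d\mu(x)\le\log K_I(f).
\]
\end{lemma}

\begin{proof}
Otherwise we can choose $K>K_I(f)$ such that the function $\alpha$ of Lemma~\ref{holder} satisfies $\int\log\alpha\,d\mu>0$. By the theorems of Birkhoff and Poincar\'e there is a recurrent point $x\in X$ for which $\pi_j=\prod_{m=0}^{j-1}\alpha(f^m(x))$ grows exponentially. Put
\[
t_0=1+\log A\sum_{j=1}^\infty\frac1{\pi_j}\quad\text{and}\quad t_{j+1}=\alpha(f^j(x))\,t_j-\log A.
\]
Then $t_{j+1}/\pi_{j+1}=t_j/\pi_j-(\log A)/\pi_{j+1}$, so that $t_j\ge\pi_j$ for all $j$. With $Y=\overline B(x,e^{-t_0})$, Lemma~\ref{holder} gives $f^j(Y)\subset\overline B(f^j(x),e^{-t_j})$. Thus $\diam f^j(Y)\to0$. As $x$ is recurrent, some iterate $f^p$ maps $Y$ into its interior. The sets $f^{pj}(Y)$ then decrease to an attracting periodic point. This point is the limit of $f^{pj}(x)$ and so lies in $X$, a contradiction.
\end{proof}

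The following argument goes back to Lyubich~\cite{Lyubich}. For uniformly quasiregular maps, \eqref{5b} is~\cite[Theorem 1.3]{KOPS}.

\begin{lemma}\label{balanced}
Suppose that $f^{-1}(X)\cap U=X$ for some open set $U$, and that every point of $X$ has exactly $d$ preimages in $X$, counted with multiplicity. Then there is an invariant measure $\mu$ on $X$ such that
\begin{equation}\label{5a}
d\,\mu(\{x\})=i(x,f)\,\mu(\{f(x)\})\quad\text{for }x\in X
\end{equation}
and
\begin{equation}\label{5b}
h_\mu(f)\ge\log d-\int\log i(x,f)\,d\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
By the hypotheses, the formula
\[
\mathcal L\varphi(y)=\frac1d\sum_{x\in X\cap f^{-1}(y)}i(x,f)\varphi(x)
\]
defines a positive operator on $C(X)$ with $\mathcal L1=1$. Its adjoint fixes a probability measure $\mu$. As $\mathcal L(\varphi\cdot(\psi\circ f))=\psi\,\mathcal L\varphi$, this measure is invariant, and its conditional measure on a fibre of $f|_X$ gives mass $i(x,f)/d$ to the point $x$. This implies~\eqref{5a}. The entropy is at least the conditional entropy of the partition into points with respect to the partition into fibres~\cite[Sections 2.8 and 2.9]{PU}, and this is the right side of~\eqref{5b}.
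\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tent}]
We begin with (ii) and put $d=\deg f$. Since $N_k(B,B)\le d^k$ for every ball $B$, Theorem~\ref{Tclose} shows that $h_\nu(f)\le\log d$ for every ergodic $\nu$ which satisfies~\eqref{1b}. This is the upper bound.

Let $X$ be the complement of the union of the basins of all attracting cycles. These basins are open, disjoint and completely invariant. If $X$ were empty, then $M$ would be a single basin, and by compactness $f^k(M)$ would tend to a finite set. Since $f$ is surjective, we conclude that $X\ne\emptyset$. Lemma~\ref{balanced}, with $U=M$, and Lemma~\ref{index} now give the lower bound.

For (iii) we use the same set $X$ and the same measure $\mu$. An atom of an invariant measure is periodic, and~\eqref{5a} shows that the local index would be equal to $d$ at each point of its cycle. As $d>K_I(f)$, the invariant measure on this cycle would violate Lemma~\ref{index}. So $\mu$ has no atoms. For $n=2$ there are only finitely many points with $i(x,f)>1$, and hence~\eqref{5b} gives $h(f)\ge\log d$. The reverse inequality is contained in~(ii).

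To prove (i) we distinguish two cases, in the spirit of~\cite[Sections 3 and 4]{BN}. Suppose first that there are arbitrarily large $R$ such that $|f(x)|>R$ for $|x|=R$. For such $R$ put $U=B(0,R)\cap f^{-1}(B(0,R))$. Then $f\colon U\to B(0,R)$ is proper, and its degree $d$ tends to $\infty$ with $R$ by Lemma~\ref{picard}. For large $R$ the set
\[
Y=\{x:|f^k(x)|\le R\text{ for all }k\ge0\}
\]
is therefore a non-empty compact subset of $U$ with $f^{-1}(Y)\cap U=Y$. Since $f$ is continuous and open, $X=\partial Y$ also satisfies $f^{-1}(X)\cap U=X$. An attracting periodic point in $Y$ is an interior point of $Y$. Thus Lemmas~\ref{index} and~\ref{balanced} yield $h(f)\ge\log(d/K_I(f))$, and so $h(f)=\infty$.

Suppose now that $\min_{|x|=R}|f(x)|\le R$ for all large $R$. Let $q=q(n,K(f))$ be as in Lemma~\ref{picard} and let $N>q$. Consider the maps $g_m(x)=f(mx)/m$ on the shells $A_j=\{x:2j<|x|<2j+1\}$, where $1\le j\le N$. On the middle sphere of $A_j$ the minimum of $|g_m|$ stays bounded as $m\to\infty$, while the maximum tends to $\infty$. As the $g_m$ omit $\infty$, no subsequence of $(g_m)$ is normal in $A_j$. By Lemma~\ref{picard} we can thus fix $m$ such that, for each $j$, we have $g_m(A_j)\supset\overline{A_i}$ for at least $N-q$ values of $i$.

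If $(j_k)$ is a sequence with $g_m(A_{j_k})\supset\overline{A_{j_{k+1}}}$ for all $k\ge0$, then by compactness there is a point $x$ with $g_m^k(x)\in\overline{A_{j_k}}$ for all $k\ge 0$. The sets $\overline{A_j}$ have distance at least $1$ from each other. So $g_m$ has topological entropy at least $\log(N-q)$ on the compact set of points whose orbits remain in their union. Since $g_m$ is conjugate to $f$ and $N$ is arbitrary, we again have $h(f)=\infty$.
\end{proof}

\section{Proof of Theorems \ref{Tdense} and \ref{Tsphere}}\label{main}

It remains to move the islands from the support of a measure to an arbitrary part of the Julia set.

\begin{theorem}\label{Tmove}
Let $M=\R^n$ or $M=S^n$, let $f\colon M\to M$ be quasiregular, and let $\log K_I(f)<h<h(f)$. Then every open set $W$ which meets $J(f)$ contains a ball $B$ satisfying~\eqref{1a}.
\end{theorem}

\begin{proof}
Choose $h'$ and an ergodic invariant measure $\nu$ with $h<h'<h_\nu(f)$, and put $X=\supp\nu$. By Lemma~\ref{count} there is a ball $B_0$ meeting $X$ such that, for each open set $Z$ meeting $X$,
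\begin{equation}\label{6a}
N_k(Z,B_0)\ge e^{h'k}\quad\text{for infinitely many }k.
\end{equation}
Taking $Z=B_0$ we see that Lemma~\ref{islands}(iii) applies to $B_0$. Let $F$ be the set which it provides. Each of the sets $M\setminus O_f^+(W)$ and $f^l(F)$, where $l\in\N$, is a countable union of compact sets of capacity zero. By Lemma~\ref{thick} some point $z\in X$ lies in none of them. Thus $z=f^l(y)$ for some $l\in\N$ and $y\in W\setminus F$. We fix $s$ such that $y\in f^s(B_0)\cap f^{s+1}(B_0)$.

If $B\subset W$ is a sufficiently small ball centred at $y$, then $N_s(B_0,B)\ge1$ and $N_{s+1}(B_0,B)\ge1$. Similarly, a sufficiently small ball $Z$ centred at $z$ satisfies $N_l(B,Z)\ge1$. Choose $k$ as in~\eqref{6a} and so large that $h'k\ge h(p+1)$, where $p=l+k+s$. Lemma~\ref{islands}(i) gives
\[
N_p(B,B)\ge e^{h(p+1)}\quad\text{and}\quad N_{p+1}(B,B)\ge e^{h(p+1)}.
\]
Every integer $m\ge p^2$ can be written as $a_1p+a_2(p+1)$ with integers $a_1,a_2\ge0$. Using Lemma~\ref{islands}(i) again, we obtain
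\[
N_m(B,B)\ge e^{h(p+1)(a_1+a_2)}\ge e^{hm}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdense} and Corollary~\ref{Cchar}]
By Theorem~\ref{Tent}(i) we may apply Theorem~\ref{Tmove} with $h$ arbitrarily large. This gives~\eqref{1a}. Different islands of $f^k$ are disjoint, so by Lemma~\ref{islands}(ii) the set $W$ contains at least $e^{hk}$ fixed points of $f^k$ for large $k$. This proves the theorem, and also that the condition in the corollary is necessary. It is sufficient by Lemma~\ref{islands}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsphere}]
In cases (a) and (b) the inequality $h(f)>\log K_I(f)$ follows from parts (ii) and (iii) of Theorem~\ref{Tent}. In case (c) it follows from Lemma~\ref{balanced}, applied to the non-empty, compact and completely invariant set $J(f)$. Theorem~\ref{Tmove} and Lemma~\ref{islands}(ii) now give the remaining assertions.
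\end{proof}

\section{Examples}\label{examples}

\begin{example}\label{Ex1}
Let $m_1\ge\dots\ge m_n\ge1$ be integers with $m_{n-1}\ge2$, let $\theta$ be irrational, and define
\[
f(x)=(m_1x_1,\dots,m_{n-1}x_{n-1},m_nx_n+\theta)
\]
on $\R^n/\Z^n$. The degree is $d=m_1\cdots m_n$ and $K_I(f)=d/m_n^n$. Lebesgue measure $\nu$ is ergodic and has entropy $\log d$, so that the upper bound in Theorem~\ref{Tent}(ii) is attained. We have
\[
\frac{h_\nu(f)-\log K_I(f)}n=\log m_n,
\]
and the components of the preimage of a small ball under $f^k$ have diameter comparable to $m_n^{-k}$. So the bound for $\lambda$ in Theorem~\ref{Tshrink} is sharp. If $m_n=1$, then $h_\nu(f)=\log K_I(f)$, these components do not shrink, and $f$ has no periodic points.

The threshold is also sharp on $S^n\subset\C^2\times\R^{n-3}$ for $n\ge3$. For $m\ge2$ the map
\[
(re^{it},w,y)\mapsto(re^{imt},e^{2\pi i\theta}w,y)
\]
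has inner dilatation $m$. Haar measure on the torus where $r=|w|=1/\sqrt2$ is ergodic and has entropy $\log m$, but all periodic points satisfy $w=0$.
\end{example}

\begin{example}\label{Ex2}
For $m\ge2$ the map $(re^{it},y)\mapsto(2re^{imt},2y)$ of $\C\times\R^{n-2}$ extends to a quasiregular self-map $f$ of $S^n$ with $\deg f=K_I(f)=m$. (For $n=2$ this example is well known; cf.~\cite{SS}.) All orbits except that of $0$ tend to $\infty$, and thus $h(f)=0$. So the lower bound in Theorem~\ref{Tent}(ii) is attained, and equality cannot be allowed in the hypothesis of Theorem~\ref{Tent}(iii).
\end{example}

To prove Theorem~\ref{Tbaker} we shall replace each repelling cycle of an expanding map by a cycle of balls on which the map is an isometry. The following lemma does this for an inverse branch near one point.

\begin{lemma}\label{surgery}
Let $K>1$ and let $\mathcal A$ be the set of $n\times n$ matrices with positive determinant, norm less than $1$ and dilatation less than $K$. Let $g$ be a $C^1$-diffeomorphism of $B(p,\tau)$ onto its image with $Dg\in\mathcal A$, and let $O\in SO(n)$. Then for all sufficiently small $r>0$ there is a $C^1$-diffeomorphism $\tilde g$ with the same domain and image such that $\tilde g=g$ outside a compact set,
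\[
\tilde g(x)=g(p)+O(x-p)\quad\text{for }|x-p|\le r,
\]
and $D\tilde g(x)\in\mathcal A$ for $|x-p|>r$.
\end{lemma}

\begin{proof}
We may assume that $p=g(p)=0$. The set $\mathcal A$ is open. It is also connected: we can decrease all singular values to the least one without increasing the dilatation, and $SO(n)$ is connected. We alter $g$ in three steps, on smaller and smaller balls.

First, a small $C^1$-perturbation makes $g$ equal to the linear map $Dg(0)$ on some ball $B(0,2t)$. Next, take a smooth map $L\colon\R\to\mathcal A$ with $L(s)=Dg(0)$ for $s\le0$ and $L(s)=O/2$ for $s\ge1$. On $B(0,2t)$ we replace $g(x)$ by $L(\sigma\log(t/|x|))x$. The derivative of this map differs from a value of $L$ by at most $\sigma\max|L'|$, so it lies in $\mathcal A$ if $\sigma>0$ is small. Now $g(x)=Ox/2$ near $0$. Finally, let $\varphi\colon[0,\infty)\to[1/2,1]$ be smooth and non-increasing, with $\varphi(s)=1$ precisely for $s\le1$, with $\varphi(s)=1/2$ for large $s$, and with $|s\varphi'(s)|\le\sigma$. For small $r$ we replace $g(x)$ near $0$ by $\varphi(|x|/r)Ox$. The singular values of the derivative are $\varphi(s)$ and $\varphi(s)+s\varphi'(s)$, where $s=|x|/r$. So for small $\sigma$ the derivative lies in $\mathcal A$ when $|x|>r$.

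The resulting map has positive Jacobian and agrees with $g$ outside a compact set. By counting preimages with the Brouwer degree we see that it is injective and has the same image as~$g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tbaker}]
We start with a quasiregular map $F$ of transcendental type and a closed half-space $H$ with the following properties.
\begin{itemize}
\item[(P1)] $F^{-1}(H)$ is the union of disjoint closed sets $T_j$, $j\in\N$, contained in the interior of $H$. Each $F\colon T_j\to H$ is a homeomorphism, and its inverse $g_j$ is a $C^1$-diffeomorphism on the interior of $H$ with $|Dg_j|\le1/2$.
\item[(P2)] $F$ maps $\R^n\setminus H$ into a bounded subset of itself, and all orbits in $\R^n\setminus H$ tend to an attracting fixed point.
\end{itemize}
For $n=2$ we take $F(z)=e^z-4$ and $H=\{z:\operatorname{Re}z\ge1\}$. For $n\ge3$ we use a Zorich map, as in~\cite{Bergweiler10a}. Let $\Phi$ be a bi-Lipschitz map of $[-1,1]^{n-1}$ onto the upper unit hemisphere, suitably oriented and extended to $\R^{n-1}$ by reflections, and put
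\[
F(x)=e^{x_n}\Phi(x_1,\dots,x_{n-1})-(0,\dots,0,a).
\]
The singular values of $DF(x)$ lie between $e^{x_n}/C$ and $Ce^{x_n}$ for some $C\ge1$. With $c=\log(2C)$, $a=e^c+c$ and $H=\{x:x_n\ge c\}$, the map $F$ sends $\{x_n\le c\}$ into $\{x_n\le-c\}$ and is a contraction on the latter half-space. So (P1) and (P2) hold, provided that $\Phi$ is a $C^1$-diffeomorphism in the open cube. To arrange this, put
\[
u(y)=\sum_{i=1}^{n-1}\frac{y_i^2}{1-y_i^2}\quad\text{and}\quad\psi=\sqrt{\frac u{1+u}} .
\]
Then $\psi(y)$ is comparable to $|y|$, the gradient $\nabla\psi$ is bounded, and $y\cdot\nabla\psi\ge\psi/n$. Also, $\psi(y)/|y|$ extends to a $C^1$-function near $0$. Hence $y\mapsto\psi(y)y/|y|$ is a bi-Lipschitz $C^1$-diffeomorphism of the open cube onto the unit ball of $\R^{n-1}$, and we compose it with an inverse stereographic projection.

Fix any $K>K(F)$. If $n$ is even, let $O$ be a rotation none of whose eigenvalues is a root of unity. If $n$ is odd, let $O$ be the identity. For a finite sequence $v=(j_1,\dots,j_p)$ in $\N$ put $g_v=g_{j_1}\circ\dots\circ g_{j_p}$. List the sequences which are not repetitions of shorter ones as $v_1,v_2,\dots$, taking one from each class of cyclic permutations.

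We modify the homeomorphisms $g_j\colon H\to T_j$ in infinitely many steps, keeping their names. At each stage they define a quasiregular map of $\R^n$ with dilatation at most $K$, which equals $g_j^{-1}$ on $T_j$ and $F$ elsewhere. Step $m$ will change this map, and each $g_j$, by at most $2^{-m}$. After step $m$ there will be a closed ball $B_v$ in the interior of $H$ for each cyclic permutation $v$ of $v_1,\dots,v_m$, such that $g_v$ acts on $B_v$ as the rotation $O^p$ about its centre, where $p$ is the length of $v$. Moreover, the $g_j$ will be $C^1$-diffeomorphisms on the interior of $H$, with $Dg_j\in\mathcal A\cup\{O\}$ everywhere and $Dg_j\in\mathcal A$ outside these balls.

To carry out step $m$, let $v_m=(j_1,\dots,j_p)$. Each $g_j$ is within distance $1$ of a contraction with constant $1/2$. So $g_{v_m}$ maps $H\cap\overline B(0,R)$ into itself for large $R$ and has a fixed point by Brouwer's theorem. We obtain points $\xi_1,\dots,\xi_{p+1}$ with $\xi_{p+1}=\xi_1$ and $g_{j_i}(\xi_{i+1})=\xi_i$. The sequences of sets $T_j$ visited by the orbits of $\xi_1,\dots,\xi_p$ differ from each other and from those of all points in the earlier balls. Hence, for small $\tau\le2^{-m-1}$, the balls $B(\xi_i,\tau)$, $1\le i\le p$, lie in the interior of $H$ and are disjoint from each other and from the earlier balls. We apply Lemma~\ref{surgery} to $g_{j_i}$ on $B(\xi_{i+1},\tau)$, with the same $r$ for all $i$. The new balls are the $\overline B(\xi_i,r)$. This completes step~$m$.

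The quasiregular maps so constructed converge uniformly to a map $f$, which is quasiregular with $K(f)\le K$ by~\cite[Theorem VI.8.6]{Rickman93}. As $|f-F|\le1$, it is of transcendental type. The $g_j$ converge uniformly as well. Their limits, again denoted by $g_j$, are $1$-Lipschitz on $H$ and are inverse to $f\colon T_j\to H$.

Let $\xi$ be a periodic point of $f$ other than the attracting fixed point in (P2), and let $q$ be its period. By (P2) the orbit of $\xi$ lies in $H$ and hence in $\bigcup_jT_j$. So $\xi$ is fixed by $g_v$ for some sequence $v$ of length $q$. This sequence is a repetition of a cyclic permutation of some $v_m$. Thus there is a ball $B$ on which $g_v$ is the rotation $O^q$ about the centre $\zeta$ of $B$. Now the fixed points of a $1$-Lipschitz map of a convex subset of $\R^n$ form a convex set. Therefore $g_v$ fixes each point of the segment from $\xi$ to any fixed point in~$B$.

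If $n$ is even, then $\zeta$ is the only fixed point in $B$, and so $\xi=\zeta$. Since $f^q(B)=B$, the point $\xi$ is not repelling, and it does not lie in $J(f)$ because $O_f^+(B)$ is bounded. If $n$ is odd, then $g_v$, and hence $f^q$, is the identity on the convex hull of $B\cup\{\xi\}$, so again $\xi$ is not repelling. The attracting fixed point is neither repelling nor in $J(f)$. Finally, for $n=2$ we have $K(F)=1$, so that $K$ may be any number greater than~$1$.
\end{proof}

\end{document}
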